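\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Alternating knots, meridian length, and Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the meridian of every hyperbolic alternating knot has length less than $2$ on the maximal cusp, which is the conjectured bound. For a knot with $c$ crossings, the length is at most $2\cos(\pi/2c)$. An estimate on volume change under Dehn filling shows that the order $c^{-2}$ of this gap is optimal. As an application, we bound the volumes of all $p/q$--surgeries on hyperbolic alternating knots with $\abs{q} \geq 4$.
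\end{abstract}

\maketitle

\section{Introduction}

The complement of a hyperbolic knot $K$ has a unique maximal cusp, and the lengths of slopes on its boundary govern the geometry of Dehn fillings. These lengths are difficult to read from a diagram. In this paper, we find the optimal upper bound on the most basic of them, the length $\ell(K)$ of the meridian, when $K$ is alternating.

The $6$--Theorem of Agol and Lackenby \cite{agol, lackenby:word} gives $\ell(K) \leq 6$ for every hyperbolic knot. Adams, Colestock, Fowler, Gillam, and Katerman \cite{acfgk} proved that an alternating knot with $c$ crossings has
$$\ell(K) \: \leq \: 3 - 6/c.$$
Their estimate has been extended to other classes of knots by Burton and Kalfagianni \cite{burton-kalf} and by Howie and Purcell \cite{howie-purcell}, but the constant $3$ has not been lowered.

The constant has long been expected to be $2$. Adams proved that $\ell(K)<2$ for two--bridge knots \cite{adams}. Futer and Purcell, and independently Schoenfeld, showed that fully augmented links have meridians of length $2$, so that highly twisted alternating knots come arbitrarily close to this value \cite{futer-purcell, purcell}. No longer alternating meridian has been found. See the discussion of this open question by Lackenby and Purcell \cite{lackenby-purcell}.

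\subsection{Meridian length}

\begin{theorem}\label{thm:main}
Let $K \subset S^3$ be a hyperbolic knot that has a reduced alternating diagram with $c$ crossings. Then
$$\ell(K) \: \leq \: 2 \cos \frac{\pi}{2c} \: < \: 2.$$
\end{theorem}

Some hypothesis on the diagram is needed, since Agol has constructed knots whose meridian lengths approach $4$ \cite{agol}.

The bound of $2$ also holds for links, and it is always witnessed at a crossing. Recall that a \emph{crossing arc} runs vertically from the overstrand to the understrand of a crossing. It is \emph{essential} if it is not homotopic into a cusp. In that case a lift of the arc to $\HH^3$ joins two distinct horoballs, and we call the distance between them the \emph{length} of the arc.

\begin{theorem}\label{thm:links}
Let $L = K_1 \cup \dots \cup K_k$ be a hyperbolic link in $S^3$ with an alternating diagram $D$. Choose disjoint horoball neighborhoods of the cusps, and let $\ell_i$ be the length of the meridian of $K_i$. Then $D$ has an essential crossing arc, joining components $K_i$ and $K_j$ (possibly equal), whose length $d \geq 0$ satisfies
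$$\ell_i \, \ell_j \, e^{d} \: < \: 4.$$
In particular, some meridian of $L$ has length less than $2$.
\end{theorem}

Every slope on a maximal cusp has length at least $1$. Thus every alternating diagram of a hyperbolic knot has a crossing arc shorter than $\log 4$. It is conjectured that \emph{all} crossing arcs of a reduced alternating diagram have length at most $\log 8$ \cite{fkp:survey, tt}. We do not prove that conjecture.

\subsection{Volume change and sharpness}

Our tool for testing Theorem \ref{thm:main} is the following result. It is stated here in the form that it takes after geometrization.

\begin{theorem}[Futer--Kalfagianni--Purcell \cite{fkp}]\label{thm:fkp}
Let $N$ be obtained from a finite--volume hyperbolic $3$--manifold $M$ by filling some of its cusps. Suppose that all filling slopes have length at least $s>2\pi$, measured on disjoint horoball neighborhoods. Then $N$ is hyperbolic, and
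$$\vol(N) \: \geq \: \left( 1 - \frac{4\pi^2}{s^2} \right)^{3/2} \vol(M).$$
\end{theorem}

Suppose that $M$ is built from regular ideal octahedra. Each of these has the largest possible volume, so Theorem \ref{thm:fkp} leaves them very little room to change shape. In this way, a volume estimate becomes an explicit estimate on the cusp that is left unfilled.

\begin{theorem}\label{thm:sharp}
Let $K(n)$ be the alternating two--bridge knot with two twist regions of $2n$ crossings each, and let $c = 4n$. If $n \geq 840$, then
$$\frac{2}{c^2} \: \leq \: 2 - \ell(K(n)) \: \leq \: \frac{15000}{c^2}.$$
\end{theorem}

It was already known that $\ell(K(n)) \to 2$. Theorem \ref{thm:sharp} supplies the rate, and shows that the dependence on $c$ in Theorem \ref{thm:main} has the correct order. We have not tried to optimize its constants.

\subsection{Volumes of surgeries}

A short meridian forces the other slopes to be long. Hence Theorem \ref{thm:main} widens the range of Theorem \ref{thm:fkp}.

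\begin{theorem}\label{thm:surgery}
Let $N$ be obtained by $p/q$--surgery on a hyperbolic alternating knot $K$, where $\abs{q} \geq 4$. Then $N$ is hyperbolic, and
$$\vol(N) \: > \: \left( 1 - \frac{14.08}{q^2} \right)^{3/2} \vol(S^3 \setminus K).$$
If $D$ is a prime, twist--reduced alternating diagram of $K$ with $\tw(D)$ twist regions, then
$$0.076 \, (\tw(D) - 2) \: < \: \vol(N) \: < \: 10 \, v_3 \, (\tw(D) - 1),$$
where $v_3 = 1.0149\ldots$ is the volume of the regular ideal tetrahedron.
\end{theorem}

The new content is the lower bound on volume. The corresponding estimate for arbitrary knots in \cite{fkp} requires $\abs{q} \geq 12$. For alternating knots with many crossings, those in \cite{burton-kalf, howie-purcell} require $\abs{q} \geq 6$. Lackenby and Purcell \cite{lackenby-purcell} can treat every non-trivial surgery, but only when the twist number is extremely large.

\subsection{Methods}

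The proof of Theorem \ref{thm:fkp}, following Gromov and Thurston, converts slope length into convexity. At distance $r$ from a cusp torus, a slope of length $\ell$ has length $f(r) = \ell e^r$. When $\ell > 2\pi$, this function can be continued across a solid torus as a solution of $f'' = kf$ with $k>0$.

Our upper bound uses no theorem from \cite{fkp}, but its proof can be phrased in terms of the same function. We evaluate $f$ at one point of $\HH^3$, once for every arc of the diagram. When $\ell \geq 2$, the resulting function $\sqrt{f}$ is strictly convex at every essential crossing. An alternating diagram supports no such function.

Several ingredients come from elsewhere. The encoding of horoballs by vectors goes back to Penner \cite{penner}. The vector form of the Wirtinger relations appears in the work of Inoue and Kabaya \cite{inoue-kabaya} and of Jo and Kim \cite{jo-kim}. The number that we attach to a crossing is equivalent to the crossing label of Thistlethwaite and Tsvietkova \cite{tt}. Our maximum principle is modeled on the familiar proof that an integer Fox coloring of a connected alternating diagram is constant. A different extremal horoball argument was used by Purcell to bound meridians of generalized augmented links by $4$ \cite{purcell}.

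\subsection{Organization of the paper}

Section \ref{sec:convexity} contains the proofs of Theorems \ref{thm:links} and \ref{thm:main}, along with a version for links in a thickened torus. Section \ref{sec:sharp} derives Theorem \ref{thm:sharp} from the volume estimate. Section \ref{sec:surgery} treats surgeries.

\section{Meridian length and convexity}\label{sec:convexity}

The argument has two steps. We first rewrite each Wirtinger relation as a linear relation among three vectors, with a coefficient that is controlled by meridian length. We then compare the sizes of these vectors over the whole diagram.

\subsection{Meridians as vectors}

For $x, v \in \CC^2$, let $\pair{x}{v} = x_1 v_2 - x_2 v_1$. For $x \neq 0$, define $T_x \in SL(2,\CC)$ by
$$T_x(v) = v + \pair{x}{v} \, x, \qquad \mbox{so that} \qquad T_x^{-1}(v) = v - \pair{x}{v} \, x.$$
Then $g T_x g^{-1} = T_{gx}$ for every $g \in SL(2,\CC)$. When $x = (a,0)$, the map $T_x$ acts on the upper half--space as the translation $z \mapsto z + a^2$. It follows that every parabolic isometry of $\HH^3$ is represented by some $T_x$, and that $x$ is unique up to sign.

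Let $L$ be an oriented hyperbolic link, and identify its group with a discrete subgroup of $PSL(2,\CC)$. Fix cusp neighborhoods with disjoint, embedded interiors. Let $\mu_i$ be the oriented meridian of $K_i$, and $\ell_i$ its length. We call $x$ a \emph{meridian vector} for $K_i$ if $T_x$ represents a conjugate of $\mu_i$ in the link group. The cusp of $K_i$ then has a lift $B_x$ centered at the fixed point of $T_x$. It is the horoball on whose boundary $T_x$ translates by distance $\ell_i$.

\begin{lemma}\label{lemma:pairing}
Let $x$ and $y$ be meridian vectors for $K_i$ and $K_j$.
\begin{itemize}
\item[(a)] If $\pair{x}{y} = 0$, then $B_x = B_y$ and $x = \pm y$.
\item[(b)] If $\pair{x}{y} \neq 0$, then $B_x \neq B_y$ and
$$\abs{\pair{x}{y}}^2 = \ell_i \, \ell_j \, e^d,$$
where $d \geq 0$ is the distance between $B_x$ and $B_y$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\pair{x}{y} = 0$, then $T_x$ and $T_y$ have the same fixed point. Hence $B_x = B_y$ and $i=j$. Write the two isometries as $g \mu_i g^{-1}$ and $h \mu_i h^{-1}$. Then $g^{-1}h$ lies in the peripheral subgroup containing $\mu_i$. That subgroup is abelian, so the two isometries agree and $x = \pm y$.

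Now suppose that $m = \pair{x}{y} \neq 0$. After applying an element of $SL(2,\CC)$, we have $x = (1,0)$ and $y = (0,m)$. Then $B_x$ is the region above height $1/\ell_i$. The isometry $z \mapsto -1/z$ conjugates $T_y$ to a translation by $m^2$, so it carries $B_y$ to the region above height $\abs{m}^2/\ell_j$. Thus $B_y$ is centered at $0$ and has Euclidean diameter $\ell_j/\abs{m}^2$. This gives $e^d = \abs{m}^2/(\ell_i \ell_j)$.
\end{proof}

The Hermitian norm of a meridian vector also has a geometric meaning. Let $P \in \HH^3$ be the point fixed by $SU(2)$, and let $r$ be the signed distance from $P$ to $B_x$. Rotating $x$ to $(\norm{x},0)$ shows that
$$\norm{x}^2 = \ell_i \, e^r.$$
This is the function $f(r)$ from the introduction.

\subsection{The maximum principle}

An \emph{arc} of a diagram runs from one undercrossing to the next. The Wirtinger presentation assigns a meridian vector to every arc, well--defined up to sign.

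Consider a crossing. Let $y$ be the vector of the arc passing over it, and let $x$ and $x'$ be the vectors of the incoming and outgoing arcs below. The Wirtinger relation says that $T_{x'} = T_y^{\pm 1} \, T_x \, T_y^{\mp 1}$. Thus, for a suitable choice of the sign of $x'$,
\begin{equation}\label{eq:crossing}
x' - x \: = \: m \, y, \qquad \mbox{where } m = \pm \pair{y}{x}.
\end{equation}
We call $\abs{m}$ the \emph{weight} of the crossing. A lift of the crossing arc joins $B_x$ to $B_y$. By Lemma \ref{lemma:pairing}, the weight is non-zero exactly when the crossing arc is essential.

\begin{lemma}\label{lemma:convex}
At a crossing of weight zero, the vectors $x$, $x'$, $y$ agree up to sign. At a crossing of non-zero weight,
$$\norm{x} + \norm{x'} \: > \: \abs{m} \, \norm{y}.$$
\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{lemma:pairing}(a) and (\ref{eq:crossing}). The second is the triangle inequality applied to (\ref{eq:crossing}). It is strict because $\pair{x}{x'} = \pm m^2 \neq 0$, so that $x$ and $x'$ are linearly independent.
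\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Since $L$ is hyperbolic, $D$ is connected and has at least one crossing. Since $D$ is alternating, every arc passes over exactly one crossing, which we call \emph{its} crossing.

Form a directed graph $G$ whose vertices are the arcs, by drawing edges from each arc to the two arcs that end under its crossing. Every vertex has two outgoing edges. It also has two incoming edges, one for each end of the arc. The underlying graph of $G$ is the $4$--valent graph of $D$, and is therefore connected. Hence $G$ has a directed Euler circuit. In particular, every vertex can be reached from every other by a directed path.

Let $S$ be the set of arcs whose vectors have the largest norm. We claim that the crossing of some arc in $S$ has non-zero weight. Suppose not. By Lemma \ref{lemma:convex}, every edge of $G$ that starts in $S$ then ends at an arc with the same vector, up to sign. That arc also lies in $S$. Following directed paths, we find that all arcs have the same vector up to sign. Then the link group is cyclic, a contradiction.

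Let $y$ be the vector of an arc provided by the claim. At its crossing, Lemma \ref{lemma:convex} gives
$$\abs{m} \, \norm{y} \: < \: \norm{x} + \norm{x'} \: \leq \: 2 \norm{y}.$$
Thus $0 < \abs{m} < 2$. The crossing arc is essential, and by Lemma \ref{lemma:pairing}(b),
$$\ell_i \, \ell_j \, e^d \: = \: \abs{m}^2 \: < \: 4. \qedhere$$
\end{proof}

\subsection{Dependence on the number of crossings}

Theorem \ref{thm:links} already shows that $\ell(K)<2$ for every hyperbolic alternating knot. To obtain the finer bound, we sum over all crossings. This needs one known fact: \emph{in a reduced alternating diagram of a hyperbolic knot, every crossing arc is essential.} See \cite{tt} or \cite{sakuma-yokota}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\ell = \ell(K)$. By the fact above and Lemma \ref{lemma:pairing}(b), every crossing has weight at least $\ell$.

Travel once along $K$, and let $x_0, \dots, x_c$ be the vectors of the successive arcs. Choose their signs one at a time so that (\ref{eq:crossing}) holds:
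$$x_{i+1} - x_i = m_i \, y_i, \qquad \abs{m_i} \geq \ell, \qquad 0 \leq i < c.$$
Then $x_c = \epsilon x_0$ for some $\epsilon = \pm 1$. Because the diagram is alternating, the list $y_0, \dots, y_{c-1}$ is a permutation of $x_0, \dots, x_{c-1}$, up to signs.

Let $V$ be the space of complex sequences $(a_0, \dots, a_c)$ with $a_c = \epsilon a_0$, with the norm $\norm{a}^2 = \sum_{i<c} \abs{a_i}^2$. Define $\Delta \colon V \to V$ by $(\Delta a)_i = a_{i+1} - a_i$ for $i<c$. Every linear functional $\varphi$ on $\CC^2$ gives an element $a_i = \varphi(x_i)$ of $V$. Since $x_0$ and $x_1$ are linearly independent, these elements form a two--dimensional subspace $W$. For $a \in W$,
\begin{equation}\label{eq:energy}
\norm{\Delta a}^2 \: = \: \sum_{i<c} \abs{m_i}^2 \abs{\varphi(y_i)}^2 \: \geq \: \ell^2 \sum_{i<c} \abs{\varphi(x_i)}^2 \: = \: \ell^2 \norm{a}^2.
\end{equation}

The sequences $a_i = \omega^i$, where $\omega^c = \epsilon$, form an orthogonal basis of $V$. They are eigenvectors of $\Delta$, with eigenvalues $\omega - 1$. Each such $\omega$ is a $2c$--th root of unity, so
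$$\abs{\omega - 1} \: \leq \: 2 \cos \frac{\pi}{2c} \qquad \mbox{unless } \omega = -1.$$
At most one basis vector has $\omega = -1$. As $\dim W = 2$, there is a non-zero $a \in W$ in the span of the others. This vector satisfies $\norm{\Delta a} \leq 2\cos(\pi/2c) \, \norm{a}$, and (\ref{eq:energy}) gives the result.
\end{proof}

\subsection{Links in a thickened torus}

The maximum principle also applies to doubly periodic diagrams. Here, the estimate from checkerboard surfaces is again $3$ \cite{howie-purcell}.

\begin{theorem}\label{thm:torus}
Let $L \subset T^2 \times (-1,1)$ be a link whose complement is hyperbolic of finite volume. Suppose $L$ has an alternating diagram $D$ on $T^2$, all of whose regions are disks. Then, for any choice of disjoint cusp neighborhoods, some meridian of $L$ has length at most $2$.
\end{theorem}

\begin{proof}
Lift $D$ to a diagram $\widetilde D$ in the plane. It is connected, because the regions of $D$ are disks. With a basepoint above the diagram, every arc of $\widetilde D$ receives a meridian vector. Lemma \ref{lemma:pairing} and equation (\ref{eq:crossing}) hold as before.

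Covering translations act on these vectors through the peripheral subgroup $\Gamma$ of the upper end $T^2 \times \{1\}$. Conjugate so that $\Gamma$ fixes $\infty$. Then $\Gamma$ preserves the seminorm $\nu(x) = \abs{x_2}$. No meridian of $L$ fixes $\infty$, so $\nu$ descends to a positive function on the finitely many arcs of $D$. Let $S$ be the set of arcs where it is largest.

Suppose the crossing of every arc in $S$ has weight zero. The directed graph argument in the proof of Theorem \ref{thm:links} shows that $S$ contains every arc, so all weights vanish. Since $\widetilde D$ is connected, all of its vectors agree up to sign. Then $\Gamma$ fixes a point of $\partial \HH^3$ other than $\infty$, which is impossible.

Hence some arc in $S$ has a crossing with $m \neq 0$. There, (\ref{eq:crossing}) gives $\abs{m} \, \nu(y) \leq \nu(x) + \nu(x') \leq 2\nu(y)$. By Lemma \ref{lemma:pairing}(b), $\ell_i \ell_j \leq \abs{m}^2 \leq 4$.
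\end{proof}

\section{Long meridians from volume estimates}\label{sec:sharp}

We prove Theorem \ref{thm:sharp} in three steps. We first show that an ideal octahedron of nearly maximal volume is nearly regular. Next, we use Theorem \ref{thm:fkp} to find two such octahedra in the complement of $K(n)$. Finally, we build an embedded cusp inside them.

\subsection{Octahedra of nearly maximal volume}

Take an oriented combinatorial octahedron, and send its vertices to any six points of $\partial \HH^3$, not necessarily distinct. The \emph{signed volume} of this configuration is the sum of the signed volumes of the four tetrahedra around an axis. By the cocycle identity for signed volume, all three axes give the same sum.

Let $\Lambda$ be the Lobachevsky function. The regular ideal octahedron has volume $v_8 = 8\Lambda(\pi/4) = 3.66386\ldots$.

\begin{lemma}\label{lemma:octahedron}
Every configuration has signed volume at most $v_8$. Suppose the signed volume is at least $v_8 - \delta^2/4$, where $0 < \delta \leq 1/40$. Then the configuration spans a convex, positively oriented ideal octahedron.

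Furthermore, place any vertex at $\infty$ and the opposite vertex at $0$. Then the other vertices $p_1, \dots, p_4$ span a quadrilateral $Q$ around $0$, with the following properties:
\begin{itemize}
\item[(a)] In each triangle $(0, p_j, p_{j+1})$, the angles at $p_j$ and $p_{j+1}$ are within $\delta$ of $\pi/4$.
\item[(b)] Each angle of $Q$ is within $\sqrt{2} \, \delta$ of $\pi/2$.
\item[(c)] The lengths of adjacent sides of $Q$ have ratio at most $e^{2\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an axis. If one of the four tetrahedra around it has non-positive signed volume, then the total is at most $3v_3 < 3.05$. So we may assume that all four are non-degenerate and positively oriented.

Put the ends of the axis at $0$ and $\infty$. Let $\theta_j, \alpha_j, \beta_j$ be the angles of the triangle $(0, p_j, p_{j+1})$, in that order. The sum of the $\theta_j$ is a multiple of $2\pi$ lying in $(0, 4\pi)$, so it equals $2\pi$. Hence $\sum (\alpha_j + \beta_j) = 2\pi$. Define
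$$F(\alpha, \beta) = \frac{v_8}{4} + \left( \alpha + \beta - \frac{\pi}{2} \right) \log \sqrt{2} - \Lambda(\alpha) - \Lambda(\beta) - \Lambda(\pi - \alpha - \beta).$$
The linear terms cancel in the sum over $j$, so the signed volume equals
\begin{equation}\label{eq:deficit}
v_8 - \sum_{j=1}^4 F(\alpha_j, \beta_j).
\end{equation}

The function $F$ and its gradient vanish at $(\pi/4, \pi/4)$. Writing $\theta = \pi - \alpha - \beta$, its Hessian is
$$\cot \alpha \, d\alpha^2 + \cot \beta \, d\beta^2 + \cot \theta \, (d\alpha + d\beta)^2.$$
This form has determinant $1$ and a positive diagonal entry $\cot\alpha + \cot\theta$. Thus $F$ is convex and non-negative, which proves the first assertion.

Let $r$ be the Euclidean distance from $(\alpha,\beta)$ to $(\pi/4,\pi/4)$. For $r \leq 0.1$, we have $\cot \alpha, \cot \beta > 0.8$ and $\cot \theta > -0.15$. The Hessian is then at least $\frac12 (d\alpha^2 + d\beta^2)$, so $F \geq r^2/4$. By convexity, $F \geq 1/400$ for $r \geq 0.1$. Since $\delta^2/4 < 1/400$, the hypothesis and (\ref{eq:deficit}) imply
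$$\sum_{j=1}^4 \left[ (\alpha_j - \pi/4)^2 + (\beta_j - \pi/4)^2 \right] \: \leq \: \delta^2.$$

This proves (a). It also proves (b), because the angles of $Q$ are $\beta_{j-1} + \alpha_j$. Applying (b) at every vertex shows that all dihedral angles are less than $\pi$, so the octahedron is convex. Finally, the law of sines gives
$$\frac{\abs{p_{j+1} - p_j}}{\abs{p_j - p_{j-1}}} \: = \: \frac{\sin \theta_j}{\sin \theta_{j-1}} \cdot \frac{\sin \alpha_{j-1}}{\sin \beta_j}.$$
The logarithm of the right side has absolute value at most
$$-\log \cos (\sqrt{2} \, \delta) + \sqrt{2} \, \delta \cot(\pi/4 - \delta) \: \leq \: 2\delta^2 + 1.5 \, \delta \: < \: 2\delta,$$
which proves (c).
\end{proof}

\subsection{Filling the Borromean rings}

Add a crossing circle around each twist region of $K(n)$, and remove the twists. The result is the Borromean rings $J \cup C_1 \cup C_2$, with complement $M$. Filling the crossing circles $C_1$ and $C_2$ recovers $N = S^3 \setminus K(n)$. Each $C_j$ bounds a \emph{crossing disk}, which $J$ punctures twice.

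We use the standard geometry of this augmented link. See the appendix to \cite{lackenby:volume}, and \cite{futer-purcell}.
\begin{itemize}
\item $M$ is glued from two regular ideal octahedra, whose faces are alternately white and shaded. Each crossing disk consists of two shaded faces.
\item In each octahedron, two opposite vertices belong to $C_1$ and $C_2$, and the other four belong to $J$. Every edge from $J$ to $J$ is the simple arc joining the two punctures of a crossing disk.
\item The cusp tori are tiled by squares, with four around each vertex, and with sides alternately white and shaded. The shaded sides join in pairs to form meridians on the cusp of $J$, and a longitude on the cusp of each $C_j$.
\item For suitable disjoint cusp neighborhoods, both filling slopes have length at least $\sqrt{4n^2+1}$.
\end{itemize}
For the rest of this section, assume $n \geq 840$ and set $\delta = 21/n \leq 1/40$.

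\begin{prop}\label{prop:filled}
The complement of two closed geodesics in $N$ decomposes into two convex ideal octahedra, glued in the same pattern as those of $M$. Both satisfy conclusions (a)--(c) of Lemma \ref{lemma:octahedron}.
\end{prop}

\begin{proof}
By Theorem \ref{thm:fkp} with $s = 2n$, the manifold $N$ is hyperbolic and
\begin{equation}\label{eq:volume}
\vol(N) \: \geq \: \left( 1 - \frac{\pi^2}{n^2} \right)^{3/2} 2v_8 \: \geq \: 2v_8 - \frac{3\pi^2 v_8}{n^2} \: > \: 2v_8 - \frac{\delta^2}{4}.
\end{equation}
The last step holds because $3\pi^2 v_8 < 109 < 21^2/4$. The cores of the two solid tori are closed geodesics in the negatively curved metric constructed in \cite{fkp}. Hence they are non-trivial and non-peripheral, and so are loxodromic in the hyperbolic structure on $N$.

Let $\rho \colon \pi_1(M) \to \pi_1(N) \subset PSL(2,\CC)$ be induced by inclusion. Lift the octahedra to the universal cover of $M$, and send their ideal vertices $\rho$--equivariantly to $\partial \HH^3$. A vertex of $J$ goes to the corresponding parabolic fixed point. A vertex of $C_j$ goes to one end of the corresponding core axis. Straightening gives a degree one map to $N$, spun about two closed geodesics. Thus the signed volumes of the two octahedra add up to $\vol(N)$. See \cite[Section 6.5]{thurston} or \cite{francaviglia}.

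Neither signed volume exceeds $v_8$. By (\ref{eq:volume}), each is at least $v_8 - \delta^2/4$, so Lemma \ref{lemma:octahedron} applies to both. The four dihedral angles around an edge are close to $\pi/2$, and their sum is a multiple of $2\pi$. The sum is therefore $2\pi$. We obtain an incomplete hyperbolic structure on $M$, together with a local isometry to $N$.

This structure is complete at $J$, where the holonomy is parabolic. At $C_j$, the holonomy group is generated by a loxodromic, and the filling slope has trivial holonomy. Thus the completion adds a closed geodesic whose cone angle is a positive multiple of $2\pi$ \cite[Sections 4.4--4.5]{thurston}. The local isometry extends to a branched covering from the completion to $N$. The two spaces have the same volume, so this covering has degree one and is an isometry.
\end{proof}

\subsection{The unfilled cusp}

Develop the tiling of a cusp torus into $\CC$, using the shapes from Proposition \ref{prop:filled}. Let $e, e' \in \CC$ be consecutive oriented shaded sides along a meridian of $J$ or a longitude of $C_j$. Two quadrilaterals lie between them at their common vertex. By Lemma \ref{lemma:octahedron}(b) and (c),
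\begin{equation}\label{eq:sides}
e'/e = \exp(u), \qquad \abs{\mathrm{Re} \, u} \leq 4\delta, \qquad \abs{\mathrm{Im} \, u} \leq 2\sqrt{2} \, \delta.
\end{equation}
These errors have order $\delta$. The next lemma shows that their effect on the weights has order $\delta^2$. Set
$$\ell_0 = 2 \cos (\sqrt{2} \, \delta).$$

\begin{lemma}\label{lemma:weight}
Let $x$ and $y$ be the meridian vectors at the ends of a lifted edge from $J$ to $J$. Then $\abs{\pair{x}{y}} \geq \ell_0$.
\end{lemma}

\begin{proof}
Let $m = \pair{x}{y}$. The ends of the edge are distinct, so Lemma \ref{lemma:pairing}(b) gives $\abs{m} \geq \ell(K(n)) \geq 1$.

The edge joins the two punctures of a crossing disk. Hence the longitude $\lambda$ of the corresponding circle $C_j$ has holonomy conjugate to one of $T_x T_y^{\pm 1}$, up to inversion. These matrices have traces $2 \mp m^2$.

On the other hand, $\lambda$ consists of two shaded sides. Place the vertex of $C_j$ at $\infty$ and apply (\ref{eq:sides}) twice. We find that $\lambda$ acts as a similarity with derivative $\exp(w)$, where
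$$\abs{\mathrm{Re} \, w} \leq 8\delta, \qquad \abs{\mathrm{Im} \, w} \leq 4\sqrt{2} \, \delta.$$
Its trace is $\pm 2\cosh(w/2)$. Comparing traces, we see that $\abs{m}$ equals either $2\abs{\cosh(w/4)}$ or $2\abs{\sinh(w/4)}$. The second quantity is less than $1$, because $\abs{w} < 1/4$. Therefore
$$\abs{m} \: = \: 2 \abs{\cosh(w/4)} \: \geq \: 2 \cos \left( \tfrac14 \, \mathrm{Im} \, w \right) \: \geq \: \ell_0. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
At every vertex belonging to $J$, take the horoball on which the meridian translates by $\ell_0$. We will show that these horoballs define an embedded cusp in $N$.

On the boundary of such a horoball, each shaded side $e$ is part of a meridian $e + e'$. By (\ref{eq:sides}) and the bound $\delta \leq 1/40$,
$$2 \: > \: \abs{e + e'} \: \geq \: \left( 1 + \exp(-4\delta) \cos(2\sqrt{2} \, \delta) \right) \abs{e} \: > \: 1.9 \abs{e}.$$
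Together with Lemma \ref{lemma:octahedron}(c), this shows that every side of every quadrilateral on the cusp of $J$ is shorter than $1.2$.

Fix one octahedron and one of its $J$--vertices. Put that vertex at $\infty$, with its horoball $B$ at height $1$, and put the opposite vertex at $0$. We use the notation from the proof of Lemma \ref{lemma:octahedron}, and write $s_j = \abs{p_{j+1} - p_j} < 1.2$. There are three things to check.

First, the four faces not incident to $\infty$ lie on hemispheres of radius $s_j/(2 \sin \theta_j) < 1$. Thus $B$ meets the octahedron in the full prism $Q \times [1,\infty)$.

Second, consider the horoball at an adjacent $J$--vertex. By the computation in Lemma \ref{lemma:pairing}(b), its signed distance from $B$ is $\log(\abs{m}^2/\ell_0^2)$. By Lemma \ref{lemma:weight}, this is non-negative.

Third, let $h$ be the Euclidean diameter of the horoball at $0$. Its boundary meets the ideal triangle $(0,p_j,p_{j+1})$ in a side of length $h s_j/(\abs{p_j}\abs{p_{j+1}})$, which is less than $1.2$. By the law of sines and Lemma \ref{lemma:octahedron}(a),
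$$h \: < \: 1.2 \, s_j \, \frac{\sin \alpha_j \sin \beta_j}{\sin^2 \theta_j} \: < \: (1.2)^2 (0.53) \: < \: 1.$$
So this horoball also misses $B$.

It follows that each octahedron contains four prisms with disjoint interiors. The prisms match across faces, because the horoballs were chosen equivariantly. By Proposition \ref{prop:filled}, their union is a horoball neighborhood of the cusp of $N$ with embedded interior. Hence
$$\ell(K(n)) \: \geq \: \ell_0 \: \geq \: 2 - 2\delta^2 \: = \: 2 - \frac{882}{n^2} \: > \: 2 - \frac{15000}{c^2}.$$
The other inequality follows from Theorem \ref{thm:main}, since $2\cos(\pi/2c) \leq 2 - 2/c^2$.
\end{proof}

\section{Volumes of surgeries on alternating knots}\label{sec:surgery}

We follow the argument given for general knots in \cite[Section 3]{fkp}, with Theorem \ref{thm:main} in place of the $6$--Theorem.

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
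Let $A$ be the area of the maximal cusp torus of $K$, and let $s$ be the length of the slope $p/q$. This slope and the meridian span a parallelogram of area $\abs{q} A$, so $s \, \ell(K) \geq \abs{q} A$. Cao and Meyerhoff proved that $A \geq 3.35$ \cite{cao-meyerhoff}. Since $\ell(K) < 2$, we obtain
$$s \: > \: 1.675 \abs{q} \: \geq \: 6.7 \: > \: 2\pi.$$
The first estimate now follows from Theorem \ref{thm:fkp}, because $(2\pi/1.675)^2 < 14.08$.

For the second, the results of Lackenby, of Agol and D.~Thurston \cite{lackenby:volume}, and of Agol, Storm, and W.~Thurston \cite{ast} give
$$\tfrac12 \, v_8 \, (\tw(D) - 2) \: \leq \: \vol(S^3 \setminus K) \: \leq \: 10 \, v_3 \, (\tw(D) - 1).$$
The lower bound on $\vol(N)$ follows from $\frac12 v_8 (1 - 14.08/16)^{3/2} > 0.076$. The upper bound follows because Dehn filling strictly decreases volume \cite[Theorem 6.5.6]{thurston}.
\end{proof}

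\end{document}
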